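\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\rng}{rng}
\newcommand{\image}{\mathbin{\text{``}}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\conc}{{}^\frown}
\newcommand{\R}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\prf}{\par\noindent\emph{Proof}. \newline}
\newcommand{\qedref}[1]{\par\hfill$\square_{\ref{#1}}$\par\medskip}

\title{Magidority without boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Magidor cardinals are defined through colorings of countable \emph{bounded} sets. In ZFC the boundedness cannot be removed, by the theorem of Erd\H{o}s and Hajnal on which Kunen's inconsistency rests. We prove that it can be removed for definable colorings, even at $\aleph_\omega$. From an extendible cardinal and a proper class of supercompact cardinals we obtain a model of ZFC${}+{}$GCH with the following property. For each $n$, every coloring of \emph{all} the subsets of $\aleph_\omega$ of size $\aleph_n$ with $\aleph_\omega$ colors, if it is ordinal definable from a subset of $\aleph_\omega$, omits colors on a set of size $\aleph_\omega$. Hence ZF${}+{}$DC$_{\aleph_\omega}$ is consistent with $\aleph_\omega$ being $\omega$-J\'onsson. In the ZFC model $\aleph_\omega$ is strongly Magidor, and all its first omitting cardinals take the least possible value.
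\end{abstract}

\maketitle

\section{Introduction}

A cardinal $\lambda$ is \emph{$\omega$-J\'onsson} iff $\lambda\rightarrow[\lambda]^{\aleph_0}_\lambda$. That is, for every $c:[\lambda]^{\aleph_0}\rightarrow\lambda$ some $A\in[\lambda]^\lambda$ satisfies $c\image[A]^{\aleph_0}\neq\lambda$. Erd\H{o}s and Hajnal \cite{ErHa} proved in ZFC that no infinite cardinal has this property, and Kunen \cite{Ku} derived his inconsistency theorem from their result. If one colors only the bounded countable sets, one gets the relation $\lambda\rightarrow[\lambda]^{\aleph_0\text{-bd}}_\lambda$, which defines a \emph{Magidor cardinal}. This notion comes from a question of Magidor (\cite{Ka}, Question 24.1), and it was studied in \cite{GH1}, \cite{GHS} and \cite{GH2}. The least $\alpha$ with $\lambda\rightarrow[\lambda]^{\aleph_0\text{-bd}}_\alpha$ is the \emph{first omitting cardinal} $\alpha_M(\lambda)$. One calls $\lambda$ \emph{strongly Magidor} iff $\lambda\rightarrow[\lambda]^{<\beta\text{-bd}}_\lambda$ for every $\beta<\lambda$, and the corresponding omitting cardinals are denoted by $\alpha_M^{<\beta}(\lambda)$.

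The examples in these papers come from rank-into-rank embeddings: I2 gives a Magidor cardinal and I1 gives a strongly Magidor one. Garti, Hayut and Shelah \cite{GHS} ask for the consistency strength of Magidority. In \cite{GH2}, Garti and Hayut control $\alpha_M(\lambda)$ by forcing while $\lambda$ remains an I1 cardinal. Making $\lambda$ itself small is a different matter. Every Magidor cardinal is J\'onsson, and whether $\aleph_\omega$ can be J\'onsson is an old problem, see \cite{Es}.

The unbounded relation has not lost its interest, since the coloring of Erd\H{o}s and Hajnal is built from a well-ordering of $[\lambda]^{\aleph_0}$. If $\lambda$ is I0, then Kunen's argument shows that no such coloring belongs to $L(V_{\lambda+1})$. So $\lambda$ is $\omega$-J\'onsson in this model, which satisfies DC$_\lambda$. Determinacy yields $\omega$-J\'onsson cardinals too, but at the price of choice for small sets. To our knowledge, an uncountable $\omega$-J\'onsson cardinal $\lambda$ together with DC$_\lambda$ has been obtained only from I0. Dimonte \cite{Di} introduced a generic form of I0 in order to bring the theory of $L(V_{\lambda+1})$ down to $\aleph_\omega$, but we know of no consistency proof for his axiom.

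We shall prove (Theorem \ref{main}) that, consistently with GCH,
$$
L(\mathcal{P}(\aleph_\omega))\models\ \aleph_\omega\rightarrow[\aleph_\omega]^{\leq\aleph_n}_{\chi,\leq\aleph_{n+1}}\quad\text{for all }n<\omega\text{ and }\chi<\aleph_\omega .
$$
The bound $\aleph_{n+1}$ is optimal. A coloring of bounded sets is coded by a subset of $\aleph_\omega$, so in the surrounding model of ZFC the cardinal $\aleph_\omega$ is strongly Magidor, and in particular J\'onsson. We assume an extendible cardinal and a proper class of supercompact cardinals. This holds in $V_\kappa$ whenever $\kappa$ is huge, so rank-into-rank embeddings play no role. We do not determine the exact consistency strength, and we do not address the conjecture of \cite{GH2} about successors of singular cardinals.

The proof has three parts. In Section 2 we arrange partition relations between cardinals which are finitely many steps apart. The device of bundling all potential counterexamples, in Lemma \ref{few}, is due to Hayut \cite{Ha}, see also \cite[Section 3]{EsHa}. Lemma \ref{resurrect} is a variant of Laver's preparation \cite{La}, close to the resurrection arguments of \cite{Ts} and \cite{Fu}. In Section 3 we add many $\omega$-sequences symmetrically, by a diagonal Prikry-type forcing in the style of \cite[Section 2]{Gi1}. A Solovay-type model at a singular cardinal was constructed, for other purposes, by Dimonte, Poveda and Thei \cite{DPT}. In Section 4 we show that in our model the color of a subset of a suitable generic set depends only on a small invariant. The approximate equivalence used there, whose precision tends to infinity, is modelled on Gitik's forcing with short extenders \cite{Gi2}.

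We write $\mu\rightarrow[\theta]^{\leq\beta}_{\chi,\leq\nu}$ iff for every $c:[\mu]^{\leq\beta}\rightarrow\chi$ there is $A\in[\mu]^\theta$ with $|c\image[A]^{\leq\beta}|\leq\nu$. The length of a sequence $u$ is $\lh(u)$. In forcing, $p\leq q$ means that $q$ is the stronger condition. A forcing notion is $\rho$-closed ($\rho$-directed-closed) iff increasing sequences (directed sets) of size less than $\rho$ have upper bounds. For basic facts about iterations, and for Silver's criterion for lifting embeddings, see \cite{Cu}.

A cardinal $\delta$ is extendible iff for every $\rho>\delta$ there is an elementary embedding $\jmath:V_\rho\rightarrow V_\zeta$ with $\crit(\jmath)=\delta$ and $\jmath(\delta)>\rho$. We quote two theorems. The first is due to Corazza \cite{Co}, and for the second see \cite[Section 14]{Cu}.

\begin{theorem}
\label{laver} Laver functions. \newline
If $\delta$ is extendible then there is $\Lambda:\delta\rightarrow V_\delta$ such that for every $\rho>\delta$ and every $x\in V_\rho$ some elementary $\jmath:V_\rho\rightarrow V_\zeta$ satisfies $\crit(\jmath)=\delta$, $\jmath(\delta)>\rho$ and $\jmath(\Lambda)(\delta)=x$.
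\end{theorem}

\begin{theorem}
\label{absorb} Absorption. \newline
Assume that $\rho<\mu<\mu'$, where $\rho$ is regular and $\mu'$ is inaccessible. If $\mathbb{Q}$ is $\rho$-closed and $|\mathbb{Q}|<\mu'$, then $\mathbb{Q}\times\Col(\rho,[\mu,\mu'))$ is forcing equivalent to $\Col(\rho,[\mu,\mu'))$.
\end{theorem}

\section{Partition relations at finite distance}

In this section we prepare the ground model. We begin with the observation that a single embedding yields a set on which infinitary colorings take few values. The number of values does not depend on the size of that set.

\begin{lemma}
\label{few} Assume that:
\begin{enumerate}
\item[$(a)$] $\eta<\eta^*$ are inaccessible and $\jmath:V_\eta\rightarrow V_{\eta^*}$ is elementary.
\item[$(b)$] $\delta=\crit(\jmath)$ and $\kappa=\jmath(\delta)>\eta$.
\item[$(c)$] $\delta\leq\beta<\theta<\eta$ are cardinals and $\beta^{<\delta}=\beta$.
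\end{enumerate}
Then $\jmath(\theta)\rightarrow[\theta]^{\leq\beta}_{\kappa,\leq 2^\beta}$.
\end{lemma}

\prf
For each triple $\tau=(\theta',\beta',\nu')$ of cardinals below $\delta$ choose $c_\tau:[\theta]^{\leq\beta'}\rightarrow\delta$ which is a counterexample to $\theta\rightarrow[\theta']^{\leq\beta'}_{\delta,\leq\nu'}$, if there is one. Let $\tau^*=(\theta,\beta,2^\beta)$, a triple of cardinals below $\kappa$, and let $c$ be the entry of $\jmath(\langle c_\tau\rangle_\tau)$ at $\tau^*$. If the conclusion of the lemma fails then, by elementarity, $c$ is a counterexample to it. So it suffices to show that $c$ takes at most $2^\beta$ values on $[\jmath\image\theta]^{\leq\beta}$.

A nonempty $x\in[\jmath\image\theta]^{\leq\beta}$ has the form $\jmath\image\rng(g)=\jmath(g)\image(\jmath\image\beta)$ for some $g:\beta\rightarrow\theta$. Define $h_g(\tau,y)=c_\tau(g\image y)$ for $\tau=(\theta',\beta',\nu')$ as above and $y\in[\beta]^{\leq\beta'}$. Then
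$$
c(x)=\jmath(h_g)(\tau^*,\jmath\image\beta),
$$
so $c(x)$ is determined by $h_g$. All the functions $h_g$ map one fixed set of size $\beta^{<\delta}=\beta$ into $\delta$, so there are at most $2^\beta$ of them.
\qedref{few}

We wish to use Lemma \ref{few} repeatedly, while collapsing cardinals above $\delta$. The next lemma restores the embeddings after each collapse.

\begin{lemma}
\label{resurrect} Resurrecting extendibility. \newline
Let $\delta$ be extendible. There is a forcing notion $\mathbb{R}$ of size $\delta$ such that, whenever $\dot{\mathbb{P}}$ is an $\mathbb{R}$-name of a $\delta$-directed-closed forcing, $\mathbb{R}*\dot{\mathbb{P}}$ forces the following. For every $\alpha$ there are an inaccessible $\eta>\alpha$ and an $\eta^+$-directed-closed forcing $\mathbb{T}$, such that in the extension by $\mathbb{T}$ some $\jmath$ and $\eta^*$ satisfy $(a)$ and $(b)$ of Lemma \ref{few}.
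\end{lemma}

\prf
Let $\Lambda$ be as in Theorem \ref{laver}, and let $\mathbb{R}$ be the following Easton support iteration of length $\delta$. A stage $\gamma$ is active iff $\gamma$ is inaccessible, $\Lambda\image\gamma\subseteq V_\gamma$, and $\Lambda(\gamma)$ is a pair whose first coordinate is an $\mathbb{R}_\gamma$-name of a $\gamma$-directed-closed forcing. At an active stage we use this forcing, and the other stages are trivial.

Let $G*g$ be generic for $\mathbb{R}*\dot{\mathbb{P}}$. There is a proper class of inaccessibles, since $\delta$ is extendible. Choose an inaccessible $\eta>\alpha,\delta$ with $\dot{\mathbb{P}}\in V_\eta$, and then $\jmath:V_{\eta+\omega}\rightarrow V_\zeta$ as in Theorem \ref{laver} for $x=(\dot{\mathbb{P}},\eta)$. Let $\kappa=\jmath(\delta)$ and $\eta^*=\jmath(\eta)$. Both are inaccessible. In $\jmath(\mathbb{R})$ the stage $\delta$ is active and no stage in $(\delta,\eta]$ is. Hence $\jmath(\mathbb{R})$ factors as $\mathbb{R}*\dot{\mathbb{P}}*\dot{\mathbb{S}}$, where $\mathbb{S}$ is $\eta^+$-directed-closed.

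Force with $\mathbb{S}$. Since $\jmath$ fixes the conditions of $\mathbb{R}$, it lifts to $V_\eta[G]$. Now $\jmath\image g$ is a directed subset of size less than $\kappa$ of the $\kappa$-directed-closed forcing $\jmath(\mathbb{P})$. Force with $\jmath(\mathbb{P})$ above an upper bound of $\jmath\image g$, and let $\mathbb{T}$ be the composition of these two steps. It is $\eta^+$-directed-closed, and after it $\jmath$ lifts to $V_\eta[G*g]$. Since $\mathbb{T}$ adds no subsets of $\eta$ and has rank below $\eta^*$, the lifted embedding maps the $V_\eta$ of the final model into its $V_{\eta^*}$.
\qedref{resurrect}

The following fact is well known. We include the proof since we need a precise form of it.

\begin{lemma}
\label{generic} Generic embeddings. \newline
Let $\mu$ be supercompact and $\theta<\mu$ an infinite cardinal. Let $V'$ be a generic extension by $\Col(\theta^+,<\mu)*\dot{\mathbb{Q}}$, where $\mathbb{Q}$ is $\mu$-directed-closed, and let $Z\in V'$. Then some $\theta^+$-closed forcing over $V'$ adds an elementary embedding $\imath:V'\rightarrow M$ into a transitive class, such that:
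\begin{enumerate}
\item[$(a)$] $\crit(\imath)=\mu$, and $M$ contains every $\theta$-sequence of ordinals.
\item[$(b)$] $\imath\rest Z\in M$ and $M\models|Z|\leq\theta^+$.
\end{enumerate}
\end{lemma}

\prf
Write $\mathbb{C}=\Col(\theta^+,<\mu)$ and $V'=V[H*h]$. Choose $\rho$ such that $\mathbb{C}*\dot{\mathbb{Q}}$ and a name for $Z$ belong to $V_\rho$. Choose $\imath:V\rightarrow N$ with $\crit(\imath)=\mu$, such that $\imath(\mu)>|V_\rho|$ and $N$ is closed under $|V_\rho|$-sequences. We have $\imath(\mathbb{C})=\mathbb{C}\times\mathbb{C}'$, where $\mathbb{C}'=\Col(\theta^+,[\mu,\imath(\mu)))$.

Apply Theorem \ref{absorb} in $N[H]$. It shows that forcing with $\mathbb{C}'$ over $V'$ produces a generic $H^*\supseteq H$ for $\imath(\mathbb{C})$ with $h\in N[H^*]$. Lift $\imath$ to an embedding of $V[H]$ into $N[H^*]$. The set $\imath\image h$ belongs to $N[H^*]$, is directed and has size less than $\imath(\mu)$ there, so it has an upper bound in $\imath(\mathbb{Q})$. Force with $\imath(\mathbb{Q})$ above this bound, and lift $\imath$ to $V'$.

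None of these steps adds $\theta$-sequences, and $N$ is closed under $\theta$-sequences. So both steps over $V'$ are $\theta^+$-closed, and $(a)$ holds. The function $\imath\rest Z$ is computed from the generic filters and the original $\imath\rest V_\rho\in N$. Finally, $H^*$ collapses $|V_\rho|$ to $\theta^+$.
\qedref{generic}

We can now build the ground model. The point is that an embedding copies a finite interval of cardinals above $\delta$ to a finite interval above $\jmath(\delta)$, and everything between the two intervals can be collapsed.

\begin{theorem}
\label{ground} Assume that $\delta$ is extendible and that there is a proper class of supercompact cardinals. Then in some generic extension $\delta$ is inaccessible and there are cardinals $\delta=\theta_0<\theta_0^*<\theta_1<\theta_1^*<\cdots$ with limit $\lambda=\delta^{+\omega}$, such that:
\begin{enumerate}
\item[$(a)$] $2^\rho=\rho^+$ whenever $\delta\leq\rho<\lambda$.
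\item[$(b)$] $\theta_m^*\rightarrow[\theta_m]^{\leq\beta}_{\chi_m,\leq\beta^+}$ whenever $\delta\leq\beta<\theta_m$, where $\chi_m=\theta_m^{+(m+2)}$.
\item[$(c)$] For every $m$ and every set $Z$, some $\theta_m^+$-closed forcing adds an embedding $\imath:V\rightarrow M$ as in Lemma \ref{generic}, with $\theta=\theta_m$ and $\mu=\theta_m^{++}$.
\end{enumerate}
\end{theorem}

\prf
Force with $\mathbb{R}$ of Lemma \ref{resurrect}, and then with a full support iteration of length $\omega$ whose $m$th step is $\theta_m^+$-directed-closed. At the beginning of step $m$ we have $\theta=\theta_m=\delta^{+k}$ for some finite $k$, and GCH holds in $[\delta,\theta)$. The step consists of four parts.

\begin{enumerate}
\item[(i)] Choose a supercompact $\mu>\theta$, which exists since so far we have used only set forcing. Force with $\Col(\theta^+,<\mu)$. Now $\mu=\theta^{++}$ and GCH holds in $[\delta,\mu)$.
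\item[(ii)] Add a Cohen subset to each of $\mu^+,\dots,\mu^{+m}$ in turn, computing each cardinal in the model reached so far. Now GCH holds in $[\delta,\chi)$, where $\chi=\mu^{+m}=\theta^{+(m+2)}$.
\item[(iii)] The forcing used after $\mathbb{R}$ is $\delta$-directed-closed, so we may force with $\mathbb{T}$ of Lemma \ref{resurrect} for some $\eta>\chi$. Let $\jmath$ be the resulting embedding, $\kappa=\jmath(\delta)$ and $\theta^*=\jmath(\theta)$. By elementarity, $\theta^*=\kappa^{+k}$ and GCH holds in $[\kappa,\jmath(\chi))$.
\item[(iv)] Force with $\Col(\chi^+,<\kappa)$. Now $\kappa=\chi^{++}$ and GCH holds in $[\delta,\jmath(\chi))$.
\end{enumerate}
Put $\theta_m^*=\theta^*$ and $\theta_{m+1}=(\theta^*)^+$. This is a finite successor of $\delta$ and it lies below $\jmath(\chi)$, so the induction continues.

Let $\delta\leq\beta<\theta$. Then $\beta^{<\delta}=\beta$ and $2^\beta=\beta^+$, so after (iii) we have $\theta^*\rightarrow[\theta]^{\leq\beta}_{\kappa,\leq\beta^+}$ by Lemma \ref{few}. The collapse in (iv) adds no new sets of size $\beta$, and it is a $\kappa$-cc subset of $V_\kappa$. Given a coloring $c:[\theta^*]^{\leq\beta}\rightarrow\chi$ after (iv), each value $c(x)$ therefore has a name in $V_\kappa$, and the assignment of these names is a coloring with $\kappa$ colors in the previous model. On a set where this assignment takes at most $\beta^+$ values, so does $c$. Thus $(b)$ holds at the end of step $m$.

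The later steps add no subsets of $\theta_{m+1}$. So they preserve the cardinals up to $\theta_{m+1}$, the instances of GCH below it, and the relation in $(b)$. This gives $\lambda=\delta^{+\omega}$, $(a)$ and $(b)$. Everything that comes after part (i) of step $m$ is $\mu$-directed-closed, so Lemma \ref{generic} gives $(c)$.
\qedref{ground}

\section{A symmetric Prikry-type model}

From now on $V$ denotes the model of Theorem \ref{ground}. In this section we add new $\omega$-sequences to $\lambda$ without adding bounded subsets, and we keep only those which depend on a bounded part of the generic object.

An \emph{$m$-tuple} is a sequence of ordinals of length less than $\theta_m^+$. Let $D_m$ be the set of $m$-tuples whose entries are below $\theta_m^*$, so $|D_m|=\theta_m^*$. A \emph{stem} of length $n$ is a member of $\prod_{m<n}D_m$. There are at most $\theta_n$ stems of length $n$. For each $m$ fix a forcing $\mathbb{D}_m$ and a name of an embedding $\imath_m$ as in Theorem \ref{ground}$(c)$, for $Z=\mathcal{P}(D_m)$.

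\begin{definition}
\label{triple} Triples.
\begin{enumerate}
\item[$(\aleph)$] $(d,u,Y)$ is an \emph{$m$-triple} iff $d\in\mathbb{D}_m$, $u$ is an $m$-tuple, $Y\subseteq D_m$ consists of tuples of length $\lh(u)$, and $d\Vdash u\in\imath_m(Y)$.
\item[$(\beth)$] $(d,u,Y)\leq(d',u',Y')$ iff $d\leq d'$, $u'$ end-extends $u$, and $y\rest\lh(u)\in Y$ for every $y\in Y'$.
\end{enumerate}
\end{definition}

The third coordinate of a triple is never empty. Since $\crit(\imath_m)>\theta_m^+$, we have the following three facts.
\begin{enumerate}
\item[(T1)] The $m$-triples are $\theta_m^+$-closed. For an upper bound take a bound of the $d$'s, the union of the $u$'s, and the set of all tuples of this length whose restrictions belong to the respective $Y$'s.
\item[(T2)] If $Y$ is split into at most $\theta_m$ pieces, then $(d,u,Y)$ has an extension $(d',u,Y')$ in which $Y'$ is one of the pieces.
\item[(T3)] If $d\Vdash w\in\imath_m(D_m)$, then $(d,u,Y)$ has an extension $(d,u\conc w,Y')$. In particular, $u$ can be lengthened at will.
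\end{enumerate}

\begin{definition}
\label{forcing} The forcing $\mathbb{P}$. \newline
A condition is a sequence $p=\langle p_m:m<\omega\rangle$ such that, for some $\ell(p)<\omega$, the part $p\rest\ell(p)$ is a stem and $p_m=(d^p_m,u^p_m,Y^p_m)$ is an $m$-triple for every $m\geq\ell(p)$. We let $p\leq q$ iff $\ell(p)\leq\ell(q)$ and:
\begin{enumerate}
\item[$(\aleph)$] $q_m=p_m$ for $m<\ell(p)$.
\item[$(\beth)$] $q_m\rest\lh(u^p_m)\in Y^p_m$ for $\ell(p)\leq m<\ell(q)$.
\item[$(\gimel)$] $p_m\leq q_m$ for $m\geq\ell(q)$.
\end{enumerate}
We write $p\leq^*q$, and call $q$ a pure extension of $p$, iff moreover $\ell(p)=\ell(q)$.
\end{definition}

If $\sigma$ is a stem of length $n\geq\ell(p)$, then $\sigma\conc p$ denotes the condition with stem $\sigma$ which agrees with $p$ from $n$ on. Let $\mathcal{F}$ be the set $\prod_m\theta_m^+$ of $V$. Define $f_p\in\mathcal{F}$ by $f_p(m)=\lh(p_m)$ for $m<\ell(p)$, and $f_p(m)=\lh(u^p_m)$ otherwise. We say that $p$ \emph{covers} $f\in\mathcal{F}$ iff $f(m)\leq f_p(m)$ for every $m\geq\ell(p)$. By (T3), every condition has a pure extension which covers $f$.

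Let $G\subseteq\mathbb{P}$ be generic, and let $z=\langle z_m:m<\omega\rangle$ be the union of its stems. If $q\in G$ and $n\geq\ell(q)$, then $(z\rest n)\conc q\in G$. The tail of $z_m$ is unrestricted, so $V[G]$ itself is of no use to us. We shall keep only the truncations
$$
z^f=\langle z_m\rest f(m):m<\omega\rangle\qquad(f\in\mathcal{F}).
$$
The truncation $\sigma^f$ of a stem is defined in the same way.

\begin{definition}
\label{model} The model $W$.
\begin{enumerate}
\item[$(\aleph)$] $\R_f$ is the collection of the sets $h[z^f]=\bigcup_{n}h(z^f\rest n)$, where $h\in V$ maps stems to subsets of $\lambda$.
\item[$(\beth)$] $\R=\bigcup_{f\in\mathcal{F}}\R_f$ and $W=L(\R)$.
\item[$(\gimel)$] An \emph{$f$-statement} has the form $L(\R,v)\models\varphi(\R,z^f,v)$, where $v\in V$. A set is \emph{$f$-definable} iff it is definable in some $L(\R,v)$ from $\R$, $z^f$ and $v\in V$.
\end{enumerate}
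\end{definition}

Notice that $\mathcal{P}(\lambda)^V\subseteq\R$, that each $z^f$ belongs to $W$, and that every member of $W$ is $f$-definable for some $f$. The following principle is immediate from the definition.
\begin{enumerate}
\item[$(*)$] Let $z,z'$ be generic sequences. If some function in $V$ sends $(z')^g\rest n$ to $z^f\rest n$ for every $n$, then $\R_f(z)\subseteq\R_g(z')$.
\end{enumerate}
Every stem belongs to $V$. Hence $\R_f\subseteq\R_g$ whenever $g$ eventually dominates $f$, and a change of finitely many $z_m$ does not affect $\R$. Replacing a stem $\sigma$ by another stem $\sigma'$ of the same length is an isomorphism between the cones above $\sigma\conc p$ and $\sigma'\conc p$. Consequently:
\begin{enumerate}
\item[$(**)$] If $\sigma^f=(\sigma')^f$, then $\sigma\conc p$ and $\sigma'\conc p$ force the same $f$-statements.
\end{enumerate}

Several arguments below proceed by \emph{running through the stems}. This means that at stage $n$ we treat the stems of length $n$ one after the other, strengthening only the coordinates $m\geq n$, and using (T1) at limits. Each coordinate is changed at finitely many stages, so the process ends with a pure extension.

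\begin{lemma}
\label{prikry} The Prikry property. \newline
Assume that $p$ covers $f$, and that for each $n\geq\ell(p)$ we are given a set $\Phi_n$ of at most $\theta_n$ many $f$-statements. Then there is $q\geq^*p$ such that $\sigma\conc q$ decides every member of $\Phi_n$, whenever $n\geq\ell(p)$ and $\sigma$ is a stem of length $n$.
\end{lemma}

\prf
By running through the stems and using (T1), it suffices to show that a single $f$-statement $\varphi$ is decided by a pure extension of any given $p$ which covers $f$.

Run through the stems of length at least $\ell(p)$. At $\sigma$, strengthen the upper part so as to decide $\varphi$ together with $\sigma$, if this is possible. We obtain $r\geq^*p$ such that $\sigma\conc r$ decides $\varphi$ whenever some pure extension of $\sigma\conc r$ does.

For a stem $\sigma$ of length $n\geq\ell(p)$, split $Y^r_n$ into three pieces, according to whether $(\sigma\conc\langle y\rangle)\conc r$ forces $\varphi$, forces $\neg\varphi$, or does neither. By (T1) and (T2) there is $q\geq^*r$, with the same tuples $u_n$, such that $Y^q_n$ lies in a single piece for every $n$ and every $\sigma$ of length $n$.

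Let $q'\geq q$ decide $\varphi$, with $\ell(q')$ minimal. We claim that $\ell(q')=\ell(p)$. Suppose not, let $\sigma\conc\langle y'\rangle$ be the stem of $q'$, and let $n=\lh(\sigma)$. Say that $q'\Vdash\varphi$. By the choice of $r$, the condition $(\sigma\conc\langle y'\rangle)\conc r$ forces $\varphi$. Since $f(n)\leq\lh(u^q_n)$, by $(**)$ the same is true for $y'\rest\lh(u^q_n)\in Y^q_n$ in place of $y'$. So it is true for every member of $Y^q_n$ and, by $(**)$ again, for every end-extension of such a member. Hence $\sigma\conc q\Vdash\varphi$. But $\sigma\conc q\geq q$, and this contradicts the minimality of $\ell(q')$.
\qedref{prikry}

\begin{corollary}
\label{capture} In $V[G]$:
\begin{enumerate}
\item[$(a)$] Every $f$-definable subset of $\lambda$ belongs to $\R_f$, and its bounded parts belong to $V$. Hence $\mathcal{P}(\lambda)\cap W=\R$, and $W$ has the same bounded subsets of $\lambda$ as $V$.
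\item[$(b)$] Let $\langle S_m:m<\omega\rangle\in V$, where $S_m$ is a set of at most $\theta_m$ bounded subsets of $\lambda$, and let $\langle s_m:m<\omega\rangle\in W\cap\prod_mS_m$. Then there are $g\in\mathcal{F}$ and $h\in V$ such that $s_m=h(z^g\rest m)$ for every $m$.
\end{enumerate}
\end{corollary}

\prf
Let $B\subseteq\lambda$ be $f$-definable, and let $\Phi_n$ consist of the statements $\alpha\in B$ for $\alpha<\theta_n$. By density, some $q\in G$ is as in Lemma \ref{prikry}. For a stem $\sigma$ of length $n\geq\ell(q)$ let $h(\sigma)=\{\alpha<\theta_n:\sigma\conc q\Vdash\alpha\in B\}$, and let $h(\sigma)=\emptyset$ for shorter stems. By $(**)$ we have $B\cap\theta_n=h(z^f\rest n)$ for every $n\geq\ell(q)$, and $(a)$ follows.

For $(b)$, choose $g$ such that the sequence is $g$-definable, and argue in the same way with the statements $s_n=s$ for $s\in S_n$. On the stems of each length $m<\ell(q)$ let $h$ take the constant value $s_m$.
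\qedref{capture}

Our next task is to restore the axiom of choice without adding subsets to $\lambda$. For this we need dependent choice of length $\lambda$.

\begin{lemma}
\label{dc} Let $F\in W$ assign a nonempty subset of $\R$ to every sequence in $W$ of members of $\R$ whose length is less than $\lambda$. Then there is $\langle B_\xi:\xi<\lambda\rangle\in W$ such that $B_\xi\in F(\langle B_\zeta:\zeta<\xi\rangle)$ for every $\xi<\lambda$.
\end{lemma}

\prf
We first prove a claim. Suppose that $r$ forces $\dot X$ to be a nonempty subset of $\R$, and that $n\geq\ell(r)$. Then some $q\geq^*r$, which agrees with $r$ below $n$, forces $\dot X\cap\R_{f_q}\neq\emptyset$.

To find $q$, run through the stems of length at least $n$. At $\sigma$, strengthen the upper part so that together with $\sigma$ it covers some $g$ and forces $\dot X\cap\R_g\neq\emptyset$, if this is possible. Every extension of the resulting $q$ has a further extension $q'$, with a stem $\sigma$ of length at least $n$, which covers some $g$ and forces $\dot X\cap\R_g\neq\emptyset$. So the attempt at $\sigma$ was successful, and the function used there is eventually dominated by $f_q$. Therefore $\sigma\conc q$, and hence $q'$, forces $\dot X\cap\R_{f_q}\neq\emptyset$. This proves the claim.

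Now let $p$ force that $F$ is as in the lemma and is $f_p$-definable by a given definition. Such conditions suffice, by density. Fix in $V$ a well-ordering of the functions $h$ of Definition \ref{model}. We define a $\leq^*$-increasing sequence $\langle p^\xi:\xi\leq\lambda\rangle$ with $p^0=p$. Writing $f_\xi=f_{p^\xi}$, we let $B_\zeta$ be $h[z^{f_{\zeta+1}}]$ for the first $h$ for which this set belongs to $F(\langle B_\varepsilon:\varepsilon<\zeta\rangle)$. We maintain that $p^\xi$ forces $B_\zeta$ to be defined for every $\zeta<\xi$.

Given $p^\xi$, the sequence $\langle B_\zeta:\zeta<\xi\rangle$ is forced to be $f_\xi$-definable. So it belongs to $W$, by Corollary \ref{capture}$(a)$ applied to a subset of $\lambda$ which codes it. If $\xi<\lambda$, let $p^{\xi+1}$ be given by the claim for $X=F(\langle B_\zeta:\zeta<\xi\rangle)$ and the least $n\geq\ell(p)$ such that $\xi<\theta_n$. Coordinate $m$ is thus strengthened only at steps $\xi<\theta_m$, so at limit steps an upper bound exists by (T1). The condition $p^\lambda$ forces that $\langle B_\xi:\xi<\lambda\rangle$ is as required.
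\qedref{dc}

Let $\mathbb{W}\in W$ be the forcing whose conditions are the sequences of members of $\R$ of length less than $(\lambda^+)^W$, ordered by end-extension.

\begin{corollary}
\label{choice} Let $H\subseteq\mathbb{W}$ be generic over $W$. Then:
\begin{enumerate}
\item[$(a)$] $W[H]$ is a model of \textup{ZFC} in which $\mathcal{P}(\lambda)=\R$, $\lambda=\delta^{+\omega}$, and $2^\rho=\rho^+$ for every $\rho\geq\delta$.
\item[$(b)$] Every subset of $W$ which is definable in $W[H]$ from parameters in $W$ belongs to $W$.
\end{enumerate}
\end{corollary}

\prf
A member of $\R$ can code a condition of $\mathbb{W}$ together with an injection of its length into $\lambda$. Given a name of a $\lambda$-sequence of ordinals, use Lemma \ref{dc} to choose codes of an increasing $\lambda$-sequence of conditions, above any given one, which decide its entries one by one. The codes show that the union is a condition, both at limit steps and at the end. So $\mathbb{W}$ adds no $\lambda$-sequences of ordinals.

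The generic filter maps $\lambda^+$ onto $\R$. Hence $W[H]=L[H']$ for some $H'\subseteq\lambda^+$, and this model satisfies ZFC and GCH from $\lambda$ on. Below $\lambda$ it agrees with $V$. Part $(b)$ holds since $\mathbb{W}$ is weakly homogeneous.
\qedref{choice}

\section{Omitting colors on unbounded sets}

In this section we prove the partition relation in $W$. The set on which colors are omitted will consist of $\theta_m$ entries of $z_m$ for each large $m$. We have to show that $W$ cannot distinguish between two subsets of it which look alike at each level. Here is the meaning of looking alike.

\begin{definition}
\label{alike} Work in an extension by $\mathbb{D}_m$, and let $u,u'\in\imath_m(D_m)$ have the same length.
\begin{enumerate}
\item[$(\aleph)$] $u\equiv_0u'$ iff $u\in\imath_m(Y)\Leftrightarrow u'\in\imath_m(Y)$ for every $Y\in\mathcal{P}(D_m)^V$.
\item[$(\beth)$] $u\equiv_{k+1}u'$ iff for every $w\in\imath_m(D_m)$ there is $w'\in\imath_m(D_m)$ with $u\conc w\equiv_ku'\conc w'$, and conversely.
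\end{enumerate}
\end{definition}

These are equivalence relations, and $\equiv_{k+1}$ refines $\equiv_k$. An \emph{index sequence} for an $m$-tuple $u$ is an $m$-tuple $\pi$ with entries below $\lh(u)$, so that $u\circ\pi$ is again an $m$-tuple. Index sequences are fixed by $\imath_m$. If $s$ is a subset of the domain of a sequence $a$, then $a[s]$ lists the entries of $a$ at the places in $s$, in their order.

\begin{lemma}
\label{level} Let $(d,u,Y)$ be an $m$-triple.
\begin{enumerate}
\item[$(a)$] Let $(d,u',Y')$ be another $m$-triple, and let $I$ be a set of at most $\theta_m$ pairs $(\pi,\pi')$ of index sequences such that $d\Vdash u\circ\pi\equiv_0u'\circ\pi'$. Let $Y^*$ be the set of $y\in Y$ such that for every $(\pi,\pi')\in I$ there is $y'\in Y'$ with $y\circ\pi=y'\circ\pi'$. Then $(d,u,Y^*)$ is an $m$-triple.
\item[$(b)$] Let $\delta\leq\beta<\theta_m$. There are $d'\geq d$, an increasing sequence $a$ of length $\theta_m$, and an equivalence relation $\sim$ on $[\theta_m]^{\leq\beta}$ with at most $\beta^+$ classes, such that $d'$ forces that $\rng(a)\subseteq\imath_m(\theta_m^*)\setminus\theta_m$, and that $u\conc a[s]\equiv_mu\conc a[t]$ whenever $s\sim t$.
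\end{enumerate}
\end{lemma}

\prf
For $(a)$ fix $(\pi,\pi')\in I$ and let $X=\{y'\circ\pi':y'\in Y'\}$. Then $d$ forces $u'\circ\pi'\in\imath_m(X)$, hence $u\circ\pi\in\imath_m(X)$, hence $u\in\imath_m(\{y\in Y:y\circ\pi\in X\})$. Now intersect these sets over $I$, using $\crit(\imath_m)>\theta_m$.

For $(b)$ write $\theta=\theta_m$, and work in the target model $M$ of $\imath_m$. It contains $\imath_m\rest\mathcal{P}(D_m)^V$, so it contains each $\equiv_k$. It satisfies $|\mathcal{P}(D_m)^V|\leq\theta^+$, so $\equiv_0$ has at most $2^{\theta^+}$ classes there. The $\equiv_{k+1}$-class of a tuple is determined by the set of $\equiv_k$-classes of its end-extensions. By GCH and induction, $\equiv_m$ has at most $(\theta^{+(m+2)})^M=\imath_m(\chi_m)$ classes in $M$.

Color each $x\in[\imath_m(\theta_m^*)\setminus\theta]^{\leq\beta}$ by the $\equiv_m$-class of $u$ followed by the increasing enumeration of $x$. By Theorem \ref{ground}$(b)$ and elementarity, some set of order type $\theta$ receives at most $\beta^+$ colors. Let $a$ enumerate it, and let $s\sim t$ iff $a\image s$ and $a\image t$ have the same color. Both $a$ and $\sim$ have size $\theta$, so they belong to $V$ and are decided by some $d'\geq d$.
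\qedref{level}

The next lemma is the heart of the proof. It supplies the homogeneity that we need, even when the coordinates to be exchanged are chosen by the generic sequence itself.

\begin{lemma}
\label{exchange} Exchanging coordinates. \newline
Assume that:
\begin{enumerate}
\item[$(a)$] $r,r'\in\mathbb{P}$, $\ell(r)=\ell(r')=n$, and $r_m=r'_m=(d_m,u_m,Y_m)$ for $m\geq n$.
\item[$(b)$] For $m\geq n$, the set $I_m$ consists of at most $\theta_m$ pairs $(\pi,\pi')$ of index sequences such that $d_m\Vdash u_m\circ\pi\equiv_mu_m\circ\pi'$.
\item[$(c)$] $h$ assigns a member of $I_m$ to every stem of length $m\geq n$, and $g=f_r$.
\end{enumerate}
Then in some generic extension there are $V$-generic filters $G\ni r$ and $G'\ni r'$, with sequences $z$ and $z'$, such that $\R(z)=\R(z')$, and $z_m\circ\pi=z'_m\circ\pi'$ whenever $m\geq n$ and $(\pi,\pi')=h(z^g\rest m)$.
\end{lemma}

\prf
Work in an extension in which $\mathcal{P}(\mathbb{P})^V$ is countable. We build increasing sequences of conditions $r^e$ and $r'^e$ for $e<\omega$, starting from $r$ and $r'$. They will satisfy $\ell(r^e)=\ell(r'^e)=n_e\geq e$. For each $m\geq n_e$ their triples $(d,u,Y)$ and $(d,u',Y')$ will have the same first coordinate, and for each $s\in I_m$ we shall have index sequences $\rho^e_{m,s}$ and $\rho'^e_{m,s}$ such that
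\begin{equation}
\label{invariant}
d\Vdash u\circ\rho^e_{m,s}\equiv_{m-e}u'\circ\rho'^e_{m,s}.
\end{equation}
For each fixed $e$, the system of all these objects belongs to $V$. The index sequences are end-extended as $e$ grows. Initially $(\rho^0_{m,s},\rho'^0_{m,s})=s$. Once the left stem is known below $m$, so is $s_m=h(z^g\rest m)$.

We describe a step in which the left side meets a given dense open set $O\in V$. By Lemma \ref{level}$(a)$, shrink each $Y$ in $r^e$ so that for every $y\in Y$ and $s\in I_m$ there is $y'\in Y'$ with $y\circ\rho^e_{m,s}=y'\circ\rho'^e_{m,s}$. Extend the resulting condition to some $\hat r\in O$ with $\ell(\hat r)>n_e$, and let $n_{e+1}=\ell(\hat r)$.

For $n_e\leq m<n_{e+1}$, the tuple $z_m=\hat r_m$ has now been chosen. By the shrinking, we can choose $z'_m\in Y'$ such that
\begin{equation}
\label{match}
z_m\circ\rho^e_{m,s_m}=z'_m\circ\rho'^e_{m,s_m}.
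\end{equation}
These tuples are added to the right stem.

For $m\geq n_{e+1}$ let $\hat r_m=(\hat d,\hat u,\hat Y)$, and notice that $m-e\geq1$. By \eqref{invariant} and the closure of $\mathbb{D}_m$ there are $d^*\geq\hat d$ and tuples $w_s$, for all $s\in I_m$, such that
$$
d^*\Vdash(u\circ\rho^e_{m,s})\conc\hat u\equiv_{m-e-1}(u'\circ\rho'^e_{m,s})\conc w_s.
$$
The new left triple is $(d^*,\hat u,\hat Y)$. The new right triple is obtained from $(d^*,u',Y')$ by appending all the $w_s$ to $u'$, using (T3). The total length stays below $\theta_m^+$. Extend $\rho^e_{m,s}$ by the list of all places of $\hat u$, and extend $\rho'^e_{m,s}$ by the list of the places occupied by $w_s$. Then \eqref{invariant} holds for $e+1$, and $r^{e+1}\in O$.

A step in which the right side meets a dense open set is symmetric. In that case the left tuples $z_m$ are chosen by induction on $m$, so that $s_m$ is known when it is needed. We alternate between the two sides and meet every dense open set of $V$ on each of them. Let $G$ and $G'$ be the generated filters.

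Since the index sequences only grow, \eqref{match} holds for every $e$ and every $m\geq n_e$. The case $e=0$ is the last assertion of the lemma. It remains to compare the two families. Fix $e>0$, and write $f=f_{r^e}$ and $f'=f_{r'^e}$. Notice that $s_m$ is determined by $z^f\rest m$.

Suppose that $r^e$ was obtained by a left step. For $m\geq n_e$, equation \eqref{match} computes $z_m\rest f(m)$ from $z'_m\rest f'(m)$ and $s_m$. By recursion on $m$, we get a function in $V$ which sends $(z')^{f'}\rest m$ to $z^f\rest m$. So $\R_f(z)\subseteq\R(z')$ by $(*)$. If $r^e$ was obtained by a right step, then \eqref{match} computes $z'_m\rest f'(m)$ from $z_m\rest f(m)$ and $s_m$, so $\R_{f'}(z')\subseteq\R(z)$. By genericity, every member of $\mathcal{F}$ is covered by $r^e$ and $r'^e$ for all large $e$. Hence $\R(z)=\R(z')$.
\qedref{exchange}

\begin{theorem}
\label{inW} If $\delta\leq\beta<\lambda$ and $\chi<\lambda$ are cardinals, then $W\models\lambda\rightarrow[\lambda]^{\leq\beta}_{\chi,\leq\beta^+}$.
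\end{theorem}

\prf
Let $p$ force that $c\in W$ is a function from $[\lambda]^{\leq\beta}$ into $\chi$, and that it is $f$-definable by a given definition. By extending $p$ we may assume that $f=f_p$, and that $\ell=\ell(p)$ satisfies $\theta_\ell>\chi+\beta^+$. It suffices to find an extension of $p$ which forces the existence of a suitable set $A$.

For $m\geq\ell$ let $S_m=[\theta_m]^{\leq\beta}$, so $|S_m|=\theta_m$. Apply Lemma \ref{level}$(b)$ to $p_m$, obtaining $d'_m$, $a_m$ and $\sim_m$. Let $p^1\geq^*p$ have the triples $(d'_m,u^p_m\conc a_m,Y^1_m)$. Here $Y^1_m$ consists of all $y\conc b$ such that $y\in Y^p_m$ and $b$ is an increasing sequence of length $\theta_m$ in $\theta_m^*\setminus\theta_m$. If $p^1\in G$, then $z_m$ begins with $(z_m\rest f(m))\conc b_m$ for such a sequence $b_m$. Put
$$
A=\bigcup_{m\geq\ell}\rng(b_m),\qquad x_{\bar s}=\bigcup_{m\geq\ell}b_m\image s_m\quad\text{for }\bar s\in\prod_{m\geq\ell}S_m.
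$$
Then $A\in W$ and $|A|=\lambda$. Since $W$ has no new bounded subsets of $\lambda$, every $x\in[A]^{\leq\beta}$ in $W$ is $x_{\bar s}$ for some $\bar s\in W$.

Choose a set $T_m$ of representatives for $\sim_m$, and let $T$ be the set $\prod_{m\geq\ell}T_m$ of $V$. Then $|T|\leq\beta^+$. The same product, computed in $W$, is equal to $T$, because its members are coded by bounded subsets of $\lambda$. The statements $c(x_{\bar t})=\gamma$, for $\bar t\in T$ and $\gamma<\chi$, are $f_{p^1}$-statements, and there are fewer than $\theta_\ell$ of them. By Lemma \ref{prikry} there are $q\geq^*p^1$ and ordinals $\gamma_{\bar t}$ such that
$$
q\Vdash c(x_{\bar t})=\gamma_{\bar t}\qquad\text{for every }\bar t\in T.
$$

For $s\in S_m$ let $\pi_s$ be the increasing enumeration of $f(m)\cup\{f(m)+\alpha:\alpha\in s\}$. Then $u^q_m\circ\pi_s=u^p_m\conc a_m[s]$, so $d^q_m$ forces $u^q_m\circ\pi_s\equiv_mu^q_m\circ\pi_t$ whenever $s\sim_mt$. By Lemma \ref{level}$(a)$ there is $q^*\geq^*q$ such that for every $m\geq\ell$, every $y\in Y^{q^*}_m$ and all $s\sim_mt$, some $y'\in Y^q_m$ satisfies $y\circ\pi_s=y'\circ\pi_t$.

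We claim that $q^*$ forces $c(x_{\bar s})=\gamma_{\bar t}$ whenever $\bar s\in W$, $\bar t\in T$, and $s_m\sim_mt_m$ for all $m\geq\ell$. Every $\bar s\in W$ has such a $\bar t$, so this will show that $c$ takes at most $\beta^+$ values on $[A]^{\leq\beta}$.

Assume that the claim fails. By Corollary \ref{capture}$(b)$ there are $r\geq q^*$, $\bar t\in T$ and $h\in V$ such that, with $g=f_r$, the condition $r$ forces the following: the sets $s_m=h(z^g\rest m)$ satisfy $s_m\sim_mt_m$ for all $m\geq\ell$, and $c(x_{\bar s})\neq\gamma_{\bar t}$. By modifying irrelevant values of $h$, we may assume that $h(\sigma)\sim_mt_m$ for every stem $\sigma$ of length $m\geq\ell$.

For $\ell\leq m<\ell(r)$, the stem of $r$ determines $s_m$. By the choice of $q^*$ there is $y'_m\in Y^q_m$ with $r_m\circ\pi_{s_m}=y'_m\circ\pi_{t_m}$. Let $r'$ be obtained from $r$ by putting $y'_m$ in place of $r_m$ for these $m$. Then $r'\geq q$. Apply Lemma \ref{exchange} to $r$ and $r'$, with $I_m=\{(\pi_s,\pi_{t_m}):s\sim_mt_m\}$ and the function $\sigma\mapsto(\pi_{h(\sigma)},\pi_{t_m})$. We get generic filters $G\ni r$ and $G'\ni r'$ with the same family $\R$, such that
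$$
z_m\circ\pi_{s_m}=z'_m\circ\pi_{t_m}\qquad\text{for every }m\geq\ell.
$$
Also $z\rest\ell=z'\rest\ell$. It follows that $z^f=(z')^f$, so $G$ and $G'$ interpret $c$ as the same function. It also follows that $x_{\bar s}$ as computed from $G$ is the same set as $x_{\bar t}$ as computed from $G'$. The color of this set is $\gamma_{\bar t}$ since $q\in G'$, and it is not $\gamma_{\bar t}$ since $r\in G$. This contradiction proves the claim.
\qedref{inW}

It remains to turn $\lambda$ into $\aleph_\omega$, and a small collapse does this.

\begin{theorem}
\label{main} Assume the consistency of \textup{ZFC} with an extendible cardinal and a proper class of supercompact cardinals. Then \textup{ZFC${}+{}$GCH} is consistent with the following statement. \newline
Let $n<\omega$ and $\chi<\aleph_\omega$, and let $c:[\aleph_\omega]^{\leq\aleph_n}\rightarrow\chi$ be ordinal definable from a subset of $\aleph_\omega$. Then there is $A\subseteq\aleph_\omega$ of size $\aleph_\omega$ such that $|c\image[A]^{\leq\aleph_n}|\leq\aleph_{n+1}$.
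\end{theorem}

\prf
Let $W[H]$ be as in Corollary \ref{choice}, and force over it with $\mathbb{C}=\Col(\omega,\delta)$. In the extension GCH holds, $|\delta^{+n}|=\aleph_n$ for every $n$, and $\lambda=\aleph_\omega$. Let $c$ be as in the statement, defined from ordinals and $B\subseteq\lambda$, and let $\beta=\delta^{+n}$. Choose a name $\dot B\subseteq\check\lambda\times\mathbb{C}$ of $B$. It is coded by a subset of $\lambda$, so it belongs to $W$. Let $\dot c$ name the object which is defined from $\dot B$ in the given way.

Work in $W[H]$. For $y\in[\lambda]^{\leq\beta}$ let $c^*(y)$ be the set of all $\gamma<\chi$ such that, for some name $\tau\subseteq\check y\times\mathbb{C}$, some condition forces that $\dot c$ is a function and $\dot c(\tau)=\gamma$. There are at most $\beta^+$ such names and $\delta$ conditions, so $|c^*(y)|\leq\beta^+$. The function $c^*$ belongs to $W$ by Corollary \ref{choice}$(b)$. Its values lie in $\mathcal{P}(\chi)$, which is well-orderable in $W$ and has size less than $\lambda$. By Theorem \ref{inW}, there is $A\in[\lambda]^\lambda$ such that $c^*$ takes at most $\beta^+$ values on $[A]^{\leq\beta}$. The union $C$ of these values has size at most $\beta^+$.

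In the final model let $x\in[A]^{\leq\aleph_n}$. By the chain condition of $\mathbb{C}$, it is contained in some $y\in[A]^{\leq\beta}$ of $W[H]$, and so it has a name $\tau\subseteq\check y\times\mathbb{C}$. Hence $c(x)\in c^*(y)\subseteq C$. Since $\beta^+=\aleph_{n+1}$, the set $A$ is as required.
\qedref{main}

The number $\aleph_{n+1}$ cannot be lowered, as one sees by coloring each set by its order type. The same coloring shows that the subsets of all sizes below $\aleph_\omega$ cannot be treated at once.

\begin{corollary}
\label{final} In the model of Theorem \ref{main}:
\begin{enumerate}
\item[$(a)$] $L(\mathcal{P}(\aleph_\omega))$ satisfies \textup{DC}$_{\aleph_\omega}$ and $\aleph_\omega\rightarrow[\aleph_\omega]^{\aleph_n}_{\aleph_\omega}$ for every $n$. In particular, $\aleph_\omega$ is $\omega$-J\'onsson there.
\item[$(b)$] $\aleph_\omega$ is strongly Magidor and J\'onsson. Moreover, $\alpha_M(\aleph_\omega)=\aleph_2$, and $\alpha_M^{<\aleph_{n+1}}(\aleph_\omega)=\aleph_{n+2}$ for every $n$.
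\end{enumerate}
\end{corollary}

\prf
It is a standard consequence of ZFC that $L(\mathcal{P}(\lambda))\models{\rm DC}_\lambda$. Every coloring in $L(\mathcal{P}(\aleph_\omega))$ is ordinal definable from a subset of $\aleph_\omega$. Given one with $\aleph_\omega$ colors, replace the colors from $\aleph_{n+2}$ on by $0$, and apply Theorem \ref{main}. Some nonzero color below $\aleph_{n+2}$ is omitted, and $(a)$ follows.

By GCH there are only $\aleph_\omega$ bounded subsets of $\aleph_\omega$. So every coloring of such sets is coded by a subset of $\aleph_\omega$, and the theorem applies to it. This includes colorings of finite sets. Hence $\aleph_\omega$ is strongly Magidor and J\'onsson, and $\alpha_M^{<\aleph_{n+1}}(\aleph_\omega)\leq\aleph_{n+2}$. Conversely, if $0<\alpha<\aleph_{n+2}$ then fix a function $e$ from $\omega_{n+1}\setminus\omega_n$ onto $\alpha$. The coloring $x\mapsto e(\otp(x))$ takes every value on the bounded subsets of size $\aleph_n$ of any set of size $\aleph_\omega$.
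\qedref{final}

We end with two open problems. The extendible cardinal was used in order to have infinitely many embeddings with one critical point, the domain of each containing the targets of the previous ones. We do not see how to arrange this from less.

\begin{question}
\label{q1} Does the consistency of Theorem \ref{main}, or merely of a Magidor cardinal, follow from that of a supercompact cardinal?
\end{question}

Our model reproduces one consequence of I0 at $\aleph_\omega$, but we have not produced an embedding of $L(\mathcal{P}(\aleph_\omega))$. Such an embedding is what the axiom of \cite{Di} requires.

\begin{question}
\label{q2} Is generic I0 at $\aleph_\omega$ consistent?
\end{question}

\end{document}
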